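\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\RCF}{R_{\mathrm{CF}}}

\begin{document}
\title{Tight Upper Bounds on Relaying over Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A source $X$ communicates with a destination $Y$, helped by a relay $Z$ that has a lossless link of rate $R_0$ to $Y$. The two observations are independent given $X$. For Gaussian links with signal-to-noise ratios $s$ at the relay and $t$ at the destination, we prove that the capacity equals
\[
\tfrac12\log(1+s+t)-\tfrac12\log\Big(1+\frac{s\,e^{-2R_0}}{1+t}\Big)
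\]
for every $R_0$ when $t\ge 3s+5/3$, and for every $s,t$ when $R_0$ exceeds an explicit threshold. This includes Cover's symmetric channel. The formula is false for small $R_0$ when $s\ge t$. For discrete channels, we determine the gap between the capacity and $C_{XY}+R_0$ up to constant factors. If the relay's link is the direct link followed by erasures of probability $\Delta$, then under a mild regularity condition the gap is of order $R_0(R_0+\sqrt\Delta)$. The strengthened cut-set bound of El Gamal, Gohari and Nair gives at most order $R_0(R_0+\Delta)$.
\end{abstract}

\section{Introduction}
The relay channel goes back to van der Meulen \cite{vdM}. Its basic bounds (decode-forward, compress-forward and the cut-set bound) are due to Cover and El Gamal \cite{CEG}. We study the primitive form posed by Cover \cite{Cover}, in which $Y$ and $Z$ are independent given $X$ and the relay has a lossless link of rate $R_0$. Its capacity $C(R_0)$ obeys
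\[
C(R_0)\le\max_{p(x)}\min\{I(X;Y)+R_0,\ I(X;Y,Z)\}\le C_{XY}+R_0 ,
\]
where $C_{XY}$ is the capacity of the direct link. We call $\Gamma(R_0):=C_{XY}+R_0-C(R_0)$ the \emph{gap}.

Zhang \cite{Zhang} showed that the cut-set bound can be loose. Xue \cite{Xue} obtained an explicit improvement by letting one node simulate the observation of the other. When $Z$ is statistically degraded from $Y$, his bound gives a gap of order $R_0^4/\log^2(1/R_0)$ for small $R_0$. For identically distributed links this was improved by Wu, \"Ozg\"ur and Xie \cite{WOX}, and then to order $R_0^2$ by Liu and \"Ozg\"ur \cite{LO}. Cover's question, the least $R_0$ with $C(R_0)=C(\infty)$, was answered in \cite{WBO} for Gaussian channels (see also \cite{BWO}) and in \cite{Liu,EGN} for discrete ones. The strongest evaluated upper bound we know for this model is that of El Gamal, Gohari and Nair \cite[Proposition 1]{EGN}, which recovers the Gaussian bound of \cite{WBO}.

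On the achievability side, see \cite{MHU} for a review and a scheme combining the two basic strategies. Compress-forward is known to be optimal for a relay that is ignorant of the codebook \cite{SES}. A general capacity formula was announced in \cite{Pon}, and a counterexample to it is given in \cite{Shiu}. As far as we know, the capacity of the Gaussian channel at finite $R_0>0$ was known only where decode-forward meets the cut-set bound.

This paper has two main results. The first is the exact order of the gap in the degraded setting of \cite{Xue}. It consists of a converse $\Gamma\ge cR_0(R_0+\sqrt\Delta)$, where $\Delta$ measures the degradation (Theorem~\ref{thm:conv}), and a matching scheme (Theorem~\ref{thm:ach}). At $\Delta=0$ the converse has the order already found in \cite{LO}. What is new is the term $\sqrt\Delta$, and the fact that neither term can be improved.

The second result is the exact capacity of the Gaussian channel when the relay is weak or $R_0$ is large (Theorem~\ref{thm:gauss}). The relay knows the codebook, and the codebook is arbitrary.

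Both converses rest on two observations.
\begin{itemize}
\item The destination can be compared with the relay through simulated observations lying between them. The early comparisons hold for all codebooks. The last involves an observation simulated from $Z$, and there we use the fact that the relay sees nothing but $Z$.
\item The last comparison has an error term, which measures how far the codebook is from an i.i.d.\ input at a suitable noise level. A codebook that makes this term large also loses rate on the direct link, and the loss pays for the error.
\end{itemize}
Simulated observations come from \cite{Xue}, and auxiliary receivers with letter-by-letter interpolation from \cite{GN,EGN}. The first step of our discrete converse is an entropy version of the smoothing in \cite{LO}. The Gaussian proof uses the I-MMSE relation \cite{GSV}, Courtade's inequality \cite{Courtade} and the F\"ollmer drift (see \cite{Lehec}). Its last stage is a perturbed form of Costa's concavity of entropy power \cite{Costa}.

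Section II collects definitions and known results. Sections III and IV treat discrete channels. Section V builds the path of simulated observations, and Section VI derives the Gaussian capacity from it. Section VII lists what remains open.

\section{Definitions, notations and known results}
Logarithms are natural. A code of length $n$ sends a uniformly chosen codeword $X^n$. The relay sends a \emph{color} $V$, a function of $Z^n$ with at most $\lceil e^{nR_0}\rceil$ values, and the destination decodes from $(Y^n,V)$. A rate is feasible if the error probability can be made to vanish, and $C(R_0)$ is the supremum of the feasible rates. By time sharing, $\Gamma$ is convex. Also $0\le\Gamma(R_0)\le R_0$.

By Fano's inequality, a feasible rate $R$ satisfies
\begin{equation}\label{fano}
nR\le I(X^n;Y^n)+H(V|Y^n)-H(V|X^n)+o(n),\qquad H(V|Y^n)\le nR_0+o(n).
\end{equation}

We quote three results.

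\subsection{Superposition with compress-forward}
By \cite[Theorem 7]{CEG} (see \cite[Section II]{MHU} for the primitive form), if $p(u,x)p(v|u,z)$ satisfies $I(U;Z)\le I(U;Y)$ and $I(V;Z|U,Y)\le R_0$, then
\begin{equation}\label{super}
C(R_0)\ge I(U;Z)+I(X;Y,V|U).
\end{equation}
This extends to Gaussian channels with a power constraint by the usual quantization \cite{EK}.

\subsection{The I-MMSE relation}
Let $A$ be a random vector with finite second moment, $O$ any side information, and $N$ an independent standard Gaussian vector. Then \cite{GSV}
\[
\frac{d}{d\tau}I(A;\sqrt\tau A+N\mid O)=\tfrac12\,\E\big|A-\E[A\mid\sqrt\tau A+N,O]\big|^2 .
\]

\subsection{Courtade's inequality}
Let $Z=G+N$ in $\mathbb R^n$, with $N$ Gaussian and independent of $(G,O)$, and let $V$ be a function of $Z$. Then \cite[Theorem 2]{Courtade}
\begin{equation}\label{courtade}
e^{\frac2n(h(Z|O)-I(G;V|O))}\ge e^{\frac2n(h(G|O)-I(Z;V|O))}+e^{\frac2n h(N)} .
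\end{equation}

\section{Upper bound when the channel is statistically degraded}
In this section and the next, the alphabets are finite and $W(y|x)$ is the direct link. Let $P^*$ achieve its capacity and put $Q=P^*W$.

\begin{definition}
$W$ is \emph{regular} if it has at least two inputs, its rows are linearly independent, and some output has positive probability under every input. The relay is \emph{$\Delta$-degraded} if $p(z|x)=\sum_yW(y|x)T(z|y)$ for a kernel $T$ with $\sum_z\min_yT(z|y)\ge\Delta$.
\end{definition}

Binary erasure and binary symmetric channels with capacity strictly between zero and one bit are regular. Every statistically degraded relay is $0$-degraded.

For a given code, put
\[
na=H(V|X^n),\qquad nb=H(V|Y^n),\qquad nd=D(P_{Y^n}\|Q^n).
\]

\begin{lemma}\label{lem:disc}
Let $W$ be regular and the relay $\Delta$-degraded. There is $K\ge1$, depending only on $W$, such that every code satisfies
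\[
b\le K\Big(\frac a\theta+\theta\min\Big\{1,\frac d\Delta\Big\}\Big)\qquad\text{for all }\theta\in(0,1].
\]
The minimum is read as $1$ if $\Delta=0$.
\end{lemma}

The proof is in Appendix A. The idea is to erase a fraction of order $\theta$ of the relay's letters. What remains tells little more about $V$ than $Y^n$ does. The erased letters matter only to the extent that the relay can predict a letter from the others, and $d/\Delta$ controls this.

\begin{theorem}\label{thm:conv}
Under the hypotheses of Lemma~\ref{lem:disc}, for $0<R_0\le1$,
\[
C(R_0)\le C_{XY}+R_0-\frac{R_0(R_0+\sqrt\Delta)}{32K^2}.
\]
\end{theorem}
\begin{proof}
Since $D(W(\cdot|x)\|Q)\le C_{XY}$ for every $x$, we have $I(X^n;Y^n)\le n(C_{XY}-d)$. So \eqref{fano} gives
\[
C_{XY}+R_0-R\ge(R_0-b)+a+d-o(1),\qquad b\le R_0+o(1).
\]
If $b\le R_0/2$ we are done. Otherwise apply the lemma twice. The choice $\theta=R_0/(4K)$ gives $a\ge R_0^2/(16K^2)$. If $\Delta>0$, the choice $\theta=\sqrt\Delta$ gives $a+d\ge R_0\sqrt\Delta/(2K)$. Averaging the two bounds proves the theorem.
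\end{proof}

\section{A matching scheme when $Y$ and $Z$ are nearly i.i.d.\ given $X$}
We now show that Theorem~\ref{thm:conv} has the right order. The source uses short inner blocks of length $m$ at rate $C_{XY}$. With constant probability, the relay can decode a block about which the destination still lacks order $\sqrt m$ nats. Saying which blocks were decoded wastes only $O(1)$ nats per block. The inner codebook is itself used as a message, so the shortness of the blocks costs nothing.

\begin{theorem}\label{thm:ach}
Let $W$ be regular, and let the relay's link be $W$ followed by independent erasures of probability $\Delta\in[0,1]$. There is $K'$, depending only on $W$, such that for all $R_0>0$,
\[
C(R_0)\ge C_{XY}+R_0-K'R_0(R_0+\sqrt\Delta).
\]
\end{theorem}
\begin{proof}
Write $C=C_{XY}$ and $i(x;y)=\log(W(y|x)/Q(y))$, extended additively to blocks. For each $x$ in the support of $P^*$, the conditional mean of $i(x;Y)$ is $C$. The variance $v$ of $i(X;Y)$ is positive. Otherwise an output $y$ that is possible under all inputs would have $W(y|x)=e^CQ(y)$ on that support, and averaging over $x$ would give $C=0$.

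Let $2\le m\le1/\Delta$ and $N=\lceil e^{mC}\rceil$. We apply \eqref{super} to $m$ uses of the channel, and let $X,Y,Z$ denote blocks. Let $U=(x(1),\dots,x(N))$ have i.i.d.\ entries of law $P^*$, and let $X=x(I)$ with $I$ uniform. Put $V=j$ if $Z$ has no erasure and $j$ is the only index with $i(x(j);Z)\ge\log(mN)$. Otherwise put $V=0$.

By Markov's inequality, some wrong index passes the test with probability at most $1/m$. Therefore
\[
H(V|U,X)=H(V|U,I)\le\log3+(\log N)/m\le C+2 .
\]

Next we bound $\ell:=H(V|U,Y)$ from below. We have
\[
-\log P(I|U,Y)=\log N-i(X;Y)+\log\big(P(Y|U)/Q^m(Y)\big),
\]
and the last term is at least $-\log m$ except with probability $1/m$. Let $E$ be the event that $V=I$ and $P(I|U,Y)\le e^{-\sqrt m}$. Up to probability $2/m$, it contains the event
\[
\{\text{no erasure},\quad i(X;Z)\ge\log(mN),\quad i(X;Y)\le mC-2\sqrt m\}.
\]
No erasure occurs with probability at least $1/4$. Given this, the pair $(i(X;Y)-mC,\ i(X;Z)-mC)/\sqrt m$ tends to two independent $\mathcal N(0,v)$ variables. So $P(E)$ is bounded away from zero for large $m$, uniformly in $\Delta$. Conditioning on the indicator of $E$,
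\[
\ell\ge\E\big[1_E\log\big(e^{\sqrt m}P(E|U,Y)\big)\big]\ge P(E)\sqrt m-1\ge c\sqrt m\qquad(m\ge m_0),
\]
where $c>0$ and $m_0$ depend only on $W$.

The block $X$ is i.i.d.\ $P^*$ and $Z$ is degraded from $Y$. Hence
\[
I(U;Y)\ge I(U;Z)=I(X;Z)-I(X;Z|U)\ge m(1-\Delta)C-I(X;Y|U).
\]
Also $I(X;Y,V|U)=I(X;Y|U)+\ell-H(V|U,X)$. So \eqref{super}, with link rate $\ell/m$ per letter, gives
\[
\Gamma(\ell/m)\le\Delta C+(C+2)/m\le(2C+2)/m .
\]
By convexity, $\Gamma(R_0)\le(2C+2)R_0/(c\sqrt m)$ whenever $R_0\le c/\sqrt m$. Take $m=\lfloor\min\{c^2/R_0^2,1/\Delta\}\rfloor$. If this is less than $m_0$, then $R_0+\sqrt\Delta$ is bounded below and $\Gamma(R_0)\le R_0$ suffices.
\end{proof}

\begin{corollary}
For the channels of Theorem~\ref{thm:ach}, $\Gamma(R_0)=\Theta\big(R_0(R_0+\sqrt\Delta)\big)$, uniformly over $R_0\in(0,1]$ and $\Delta\in[0,1]$. In particular, when the two links are identically distributed, $C(R_0)$ has slope one at $R_0=0$.
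\end{corollary}

\textbf{Example: the binary erasure channel.} Let the erasure probabilities be $\epsilon\in(0,1)$ at the destination and $\epsilon'\ge\epsilon$ at the relay. Then $\Delta=(\epsilon'-\epsilon)/(1-\epsilon)$, and the gap is of order $R_0(R_0+\sqrt{\epsilon'-\epsilon})$, with constants depending only on $\epsilon$. For $\epsilon=\epsilon'=1/2$, the case plotted in \cite{Xue}, the true order is $R_0^2$.

\begin{remark}\label{rem:egn}
The bound of \cite[Proposition 1]{EGN} is
\begin{equation}\label{egn}
\max_{p(x)p(v|x,z)}\min\big\{I(X;Y,V)-I(V;X|Z),\ \ I(X;Y)+R_0-I(V;Z|X)\big\}.
\end{equation}
For the channels of Theorem~\ref{thm:ach} it is at least $C_{XY}+R_0-O(R_0(R_0+\Delta))$; see Appendix B. So the gap in Theorem~\ref{thm:conv} is larger by an unbounded factor as $\Delta\to0$ with $R_0=o(\sqrt\Delta)$. The paper \cite{EGN} also has a bound with a free auxiliary receiver, which we have not evaluated for these channels.
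\end{remark}

\section{Channel simulation along a path}
We turn to Gaussian links. From now on $X,Y,Z$ are vectors in $\mathbb R^n$,
\[
Y=X+N/\sqrt t,\qquad Z=X+N'/\sqrt s,\qquad \E|X|^2\le n,
\]
with $N,N'$ independent standard Gaussian vectors. We write $\langle A,B\rangle=\E[A\cdot B]$ and $\|A\|^2=\langle A,A\rangle$. Fix $s,t,R_0>0$ and put
\begin{equation}\label{params}
S=1+s+t,\qquad \mu=\frac{s}{s+(1+t)e^{2R_0}},\qquad \RCF=\tfrac12\log\big(S(1-\mu)\big).
\end{equation}
Thus $\RCF$ is the expression in the abstract, and $\mu$ is its derivative in $R_0$. Put also
\[
\theta_0=\mu S/s\in(\mu,1),\qquad \zeta=\theta_0/(1-\theta_0),\qquad \xi=\zeta/s .
\]
A Gaussian input and a Gaussian test channel with noise variance $\xi$ achieve $\RCF$ in \eqref{super}, with $U$ constant.

\subsection{The inequality to be proved}
Let $X_\tau$ be $X$ plus Gaussian noise of variance $1/\tau$ per coordinate, and let $\mmse(\tau)=\|X-\E[X|X_\tau]\|^2$. The \emph{loss} of the codebook is
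\[
\Lambda(\tau)=\tfrac n2\log(1+\tau)-I(X;X_\tau).
\]
It is nonnegative and nondecreasing, because $2\Lambda'(\tau)=n/(1+\tau)-\mmse(\tau)\ge0$. Define
\[
\ell(\theta)=\frac{1-\mu}2\log\frac{1-\mu}{\theta-\mu}+\frac12\log\theta,\qquad L_0=(1-\mu)H(V|Y)-H(V|X).
\]
Substitution gives $\ell(1)=0$ and $\frac12\log(1+t)+\ell(\theta_0)=\RCF-\mu R_0$. By \eqref{fano}, $nR\le I(X;Y)+L_0+n\mu R_0+o(n)$. Hence $C(R_0)=\RCF$ as soon as every code satisfies
\begin{equation}\label{goal}
L_0-n\ell(\theta_0)\le\Lambda(t).
\end{equation}

\subsection{Simulated observations}
Let $B$ be an independent standard Brownian motion in $\mathbb R^n$. For $0\le\rho\le\gamma$ and $\sigma\ge0$, define
\[
\tilde Z_\rho=\rho Z+B_\rho,\qquad \tilde Y_\sigma=\sqrt\sigma X+N,\qquad J=(\tilde Z_\rho,\tilde Y_\sigma).
\]
Let $\cF_\gamma$ be generated by $X$, $N$ and $(\tilde Z_u)_{u\le\gamma}$, and put
\[
G_\gamma=\E[Z|\cF_\gamma]=\frac{sX+\tilde Z_\gamma}{s+\gamma}.
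\]
Then $Z-G_\gamma$ is Gaussian with variance $1/(s+\gamma)$ per coordinate and is independent of $\cF_\gamma$. We follow the quantity
\[
L=(1-\mu)H(V|J)-H(V|\cF_\gamma).
\]
It equals $L_0$ at $(\rho,\sigma,\gamma)=(0,t,0)$. It tends to $0$ as $\rho,\gamma\to\infty$ with $\sigma$ fixed, by martingale convergence.

Time is measured by $\theta=\theta(\gamma)$, where
\[
\frac1{1-\theta(\gamma)}=1+\xi(s+\gamma),\qquad\text{so that}\quad\theta(0)=\theta_0,\quad d\theta=\xi(1-\theta)^2d\gamma .
\]
Put
\[
\kappa=\frac s{s+\rho},\qquad A=1+\sigma+s(1-\kappa),\qquad v=\frac1{s+\rho}+\frac{\kappa^2}A .
\]
As an observation of $X$, the pair $J$ has signal-to-noise ratio $A-1$. For a standard Gaussian input, $v$ would be the variance of $Z$ given $J$.

The central object is
\[
M_\gamma=\E\big[Z+\xi(s+\gamma)(Z-G_\gamma)\,\big|\,V,\cF_\gamma\big]=G_\gamma+\frac{\E[Z|V,\cF_\gamma]-G_\gamma}{1-\theta(\gamma)} .
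\]
Since $(s+\gamma)(Z-G_\gamma)=s(Z-X)-B_\gamma$, this is a martingale in the filtration $\sigma(V,\cF_\gamma)$. Also $\E[M_\gamma|\cF_\gamma]=G_\gamma$. For the Gaussian test channel, $M_\gamma$ would equal the quantized signal at all times. Finally, let $\bar Z=\E[Z|J]$ and
\begin{align*}
x&=\E[X|V,J]-\E[X|J], & z&=\E[Z|V,J]-\bar Z,\\
m&=\E[M_\gamma|V,J]-\bar Z, & \delta&=\|M_\gamma-\E[M_\gamma|V,J]\|^2 .
\end{align*}

\begin{lemma}\label{lem:id}
We have $\delta\ge\|M_\gamma-M_\rho\|^2$ and
\begin{equation}\label{zmx}
z=(1-\theta(\rho))(m+\zeta x).
\end{equation}
Along any piecewise smooth path with $\rho\le\gamma$ on which
\begin{equation}\label{vpath}
v=\xi(1-\theta)/(\theta-\mu),
\end{equation}
we have
\begin{equation}\label{master}
-2\xi\,d(L-n\ell)=(1-\mu)\,\xi\big(\|z\|^2d\rho+\|x\|^2d\sigma\big)-\big(\|m\|^2+\delta+2\kappa^2\Lambda'(A-1)\big)d\theta .
\end{equation}
\end{lemma}
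\begin{proof}
The pair $(V,J)$ is $\sigma(V,\cF_\rho)$-measurable. This gives the bound on $\delta$, and allows us to compute $m$ with $M_\rho$ in place of $M_\gamma$. Since $G_\rho-\kappa X$ is a function of $J$, we get $m=\kappa x+(z-\kappa x)/(1-\theta(\rho))$. This is \eqref{zmx}, because $\kappa\,\theta(\rho)/(1-\theta(\rho))=\zeta$.

Apply the I-MMSE relation with and without conditioning on $V$, and subtract. This gives
\begin{align*}
-2\,dH(V|J)&=\|z\|^2d\rho+\|x\|^2d\sigma,\\
-2\xi\,dH(V|\cF_\gamma)&=\xi\,\|\E[Z|V,\cF_\gamma]-G_\gamma\|^2d\gamma=\|M_\gamma-G_\gamma\|^2d\theta .
\end{align*}
Expanding $\|M_\gamma-\bar Z\|^2$ orthogonally in two ways gives
\[
\|M_\gamma-G_\gamma\|^2+\|G_\gamma-\bar Z\|^2=\|m\|^2+\delta .
\]
Moreover,
\begin{align*}
\|G_\gamma-\bar Z\|^2&=\|G_\gamma-G_\rho\|^2+\kappa^2\mmse(A-1)\\
&=n\Big(v-\frac1{s+\gamma}\Big)-2\kappa^2\Lambda'(A-1).
\end{align*}
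Under \eqref{vpath},
\begin{equation}\label{vnu}
v-\frac1{s+\gamma}=\frac{\xi\mu(1-\theta)}{\theta(\theta-\mu)}=-2\xi\ell'(\theta).
\end{equation}
Combining these identities gives \eqref{master}.
\end{proof}

\subsection{First stage: trading $Y$ for a noisy copy of $Z$}
Let
\begin{equation}\label{stage1}
\rho=\gamma,\qquad 1+s+\sigma=S\,\frac{1-\theta}{1-\theta_0}=\frac{s\zeta}\mu(1-\theta),\qquad\theta_0\le\theta\le\theta_1,
\end{equation}
where $\theta_1$ is the time at which $\sigma=0$. On this stage
\[
\kappa=\zeta\,\frac{1-\theta}\theta,\qquad A=S\,\frac{1-\theta}{1-\theta_0}\Big(1-\frac\mu\theta\Big),
\]
and \eqref{vpath} follows by substitution. Write $L(\theta)$ for the value of $L$ along the path.

\begin{lemma}\label{lem:stage1}
For $\theta\in[\theta_0,\theta_1]$,
\[
L_0-n\ell(\theta_0)\le L(\theta)-n\ell(\theta)-\Pi(\theta),
\]
where $\Pi\ge0$ is nondecreasing and satisfies
\begin{equation}\label{penalty}
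\Lambda(t)+\Pi(\theta)\ge(1-\theta)^2\Lambda(A(\theta)-1).
\end{equation}
\end{lemma}
\begin{proof}
Here $\xi\,d\sigma=-\zeta^2d\theta/\mu$. By \eqref{zmx} and the Cauchy--Schwarz inequality,
\[
\xi\big(\|z\|^2d\rho+\|x\|^2d\sigma\big)=\Big(\|m+\zeta x\|^2-\frac{\|\zeta x\|^2}\mu\Big)d\theta\le\frac{\|m\|^2}{1-\mu}\,d\theta .
\]
So \eqref{master} gives the first claim, with
\[
\Pi(\theta)=\int_{\theta_0}^\theta\frac{\kappa^2}\xi\Lambda'(A-1)\,d\theta'=\int_{\kappa(\theta)}^1s(1-\theta')^2\Lambda'(A-1)\,d\kappa .
\]
In the last integral $\theta'\le\theta$. Also $s\ge-dA/d\kappa$, because $\sigma$ increases with $\kappa$. Therefore $\Pi(\theta)\ge(1-\theta)^2[\Lambda(A(\theta)-1)-\Lambda(t)]$, which implies \eqref{penalty}.
\end{proof}

\section{The capacity of the Gaussian relay channel}
\begin{theorem}\label{thm:gauss}
With the notation \eqref{params},
\[
C(R_0)=\tfrac12\log(1+s+t)-\tfrac12\log\Big(1+\frac{s\,e^{-2R_0}}{1+t}\Big)
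\]
whenever one of the following holds:
\begin{enumerate}
\item[(a)] $t\ge1+s+\sqrt{s(1+s+t)}$;
\item[(b)] $\mu\log(e/\mu)\le t^2/(32S^2)$.
\end{enumerate}
\end{theorem}

Condition (a) does not involve $R_0$. It is equivalent to $t\ge1+\frac12\big(3s+\sqrt{9s^2+8s}\big)$, and so holds if $t\ge3s+5/3$. Condition (b) holds for any $s,t$ once $R_0$ is large, since $\mu$ decreases to $0$. In Cover's symmetric case with $s=t\ge1$, it holds for every $R_0\ge6$ bits. The two conditions correspond to two ways of finishing the path.

\subsection{When the relay is weak}
Here we stop in the interior of the first stage.

\begin{lemma}\label{lem:weak}
For $\theta\in(\theta_0,\theta_1)$,
\[
L(\theta)-n\ell(\theta)\le\mu\Lambda(\tau^*),\qquad \tau^*=\frac s{1-\kappa}+\frac{(1+s)^2}\sigma .
\]
\end{lemma}
\begin{proof}
Write $G=G_\rho$ and $\nu=1/(s+\rho)$, and introduce the linear estimates
\[
\hat X=(\sqrt\sigma\,\tilde Y_\sigma+\kappa\tilde Z_\rho)/A,\qquad O=G-\kappa(X-\hat X).
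\]
Then $O$ is a function of $J$, and $H(V|\cF_\rho)=H(V|G,O)$. Hence
\[
L\le(1-\mu)H(V|O)-H(V|G,O)=I(G;V|O)-\mu I(Z;V|O).
\]
Apply \eqref{courtade} together with $p+q\ge(p/\mu)^\mu(q/(1-\mu))^{1-\mu}$. This gives
\begin{equation}\label{lin}
L\le h(Z|O)-\mu h(G|O)-(1-\mu)h(Z-G)+\tfrac n2\log\big(\mu^\mu(1-\mu)^{1-\mu}\big).
\end{equation}

Each of $O$, $(Z,O)$ and $(G,O)$ is a linear function of $X$ plus independent nondegenerate Gaussian noise. Its entropy therefore equals its value for a standard Gaussian input, minus $\Lambda$ at its signal-to-noise ratio. A direct calculation gives
\[
A(X-\hat X)+sG=(1+s)X-\sqrt\sigma N .
\]
So $(G,O)$ is equivalent to two observations of $X$ with independent noises, and its signal-to-noise ratio is $\tau^*$. Since $\Lambda$ is nonnegative and nondecreasing,
\[
h(Z|O)\le\tfrac n2\log(2\pi ev),\qquad h(G|O)\ge\tfrac n2\log\big(2\pi e(v-\nu)\big)-\Lambda(\tau^*).
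\]
Insert these bounds in \eqref{lin}, and use \eqref{vpath}, \eqref{vnu} and $\nu=\xi(1-\theta)/\theta$. The right side becomes $n\ell(\theta)+\mu\Lambda(\tau^*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}(a)]
The variable $y=(\theta-\theta_0)/(1-\theta_0)$ ranges over $(0,t/S)$. We have $\sigma=t-Sy$ and $1-\kappa=y/\theta\ge y$. With the best choice of $y$,
\[
\tau^*\le\min_y\Big\{\frac sy+\frac{(1+s)^2}{t-Sy}\Big\}=\frac{(\sqrt{sS}+1+s)^2}t\le t .
\]
Lemmas~\ref{lem:stage1} and~\ref{lem:weak} now give \eqref{goal}.
\end{proof}

\subsection{When the link rate is large}
Here we complete the first stage and continue with a second one. Let $\theta(\gamma_1)=\theta_1$, and set
\begin{equation}\label{stage2}
\sigma=0,\qquad\rho=\mu\gamma_1+(1-\mu)\gamma,\qquad\gamma\ge\gamma_1 .
\end{equation}
Now $1/v=\rho+s/(1+s)$, while \eqref{vpath} says that $1/v=(1-\mu)(s+\gamma)-\mu/\xi$. These agree at $\gamma_1$ and have the same slope, so \eqref{vpath} still holds.

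The error on this stage is measured by
\[
\psi_\tau=(1+\tau)\E[X|X_\tau]-\tau X_\tau,\qquad\Phi(\tau)=\|\psi_\tau\|^2,
\]
which vanish for a standard Gaussian input. Suppose $\tau<\tau'$ and $X_\tau$ is obtained from $X_{\tau'}$ by adding independent noise. Then $\E[X_{\tau'}|X,X_\tau]=X+(\tau/\tau')(X_\tau-X)$, and so
\begin{equation}\label{psimart}
\E[\psi_{\tau'}|X_\tau]=\psi_\tau .
\end{equation}
In particular $\Phi$ is nondecreasing. Also
\[
\Phi(\tau)=\|X\|^2+n\tau-(1+\tau)^2\mmse(\tau)\le2(1+\tau)^2\Lambda'(\tau).
\]
Integrating, we obtain
\begin{equation}\label{lamphi}
\Lambda(\tau)\ge\frac{\Phi(s')}2\Big(\frac1{1+s'}-\frac1{1+\tau}\Big)\qquad(\tau\ge s').
\end{equation}

\begin{lemma}\label{lem:stage2}
Let $\beta>0$ and $s'=s+\mu(1+s)/\beta$. Then
\[
L(\theta_1)-n\ell(\theta_1)\le\frac{\mu\,\Phi(s')}{2(1+s)}\Big[3+2(1+\beta)^2\,\frac\beta\mu\log\Big(1+\frac1\beta\Big)\Big].
\]
\end{lemma}

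The proof is in Appendix C. The point is that the bound is linear in $\Phi$. A direct estimate gives $\sqrt\Phi$, which the loss $\Lambda$ could not absorb. To avoid the square root, we show that the first-order error can only come from the movement of the martingale $M$. The term $\delta$ in \eqref{master} pays for this movement, because $\gamma$ runs ahead of $\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}(b)]
Put $\vartheta=t/S$. Condition (b) gives $\mu\le1/32$, and hence $\mu\le\vartheta^2/64$. Take $\beta=2\mu/\vartheta\le1/32$, so that $s'=s+(1+s)\vartheta/2$. We have $4(1+\beta)^2<4.3$ and $1+1/\beta\le1/\mu$. Lemma~\ref{lem:stage2} and (b) therefore give
\begin{equation}\label{err}
L(\theta_1)-n\ell(\theta_1)\le\frac{\Phi(s')}{2(1+s)}\cdot\frac{4.3\,\mu\log(e/\mu)}\vartheta\le\frac{\vartheta\,\Phi(s')}{12(1+s)} .
\end{equation}

We claim that
\begin{equation}\label{pay}
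\Lambda(t)+\Pi(\theta_1)\ge\tfrac23\,\Lambda(s+3t/4).
\end{equation}
This is clear if $t\ge4s$. If $t<4s$, then $\theta_0\le4\mu/\vartheta\le1/16$. Define $\theta$ by $1-\theta=(1-\theta_0)(1-\sqrt\mu)$. Since $\sqrt\mu\le\vartheta/8$, we have $\theta\le\theta_1$ and $(1-\theta)^2\ge(\frac{15}{16}\cdot\frac78)^2>\frac23$. Since $\theta\ge\sqrt\mu$, we have $A(\theta)\ge S(1-\sqrt\mu)^2\ge S-t/4$. So \eqref{pay} follows from \eqref{penalty}.

Finally, \eqref{lamphi} and $1+s=S(1-\vartheta)$ give
\[
\Lambda(s+3t/4)\ge\frac{\Phi(s')}{2(1+s)}\Big(\frac1{1+\vartheta/2}-\frac{1-\vartheta}{1-\vartheta/4}\Big)\ge\frac{\vartheta\,\Phi(s')}{8(1+s)} .
\]
Thus the right side of \eqref{err} is at most $\Lambda(t)+\Pi(\theta_1)$, and Lemma~\ref{lem:stage1} gives \eqref{goal}.
\end{proof}

\subsection{Discussion on Theorem~\ref{thm:gauss}}
The bound \eqref{egn} is strictly larger than $\RCF$ for all $s,t,R_0>0$. To see this, take a Gaussian input and $V=Z+\epsilon X+\mathcal N(0,\xi)$. The first term in \eqref{egn} increases to first order in $\epsilon$, and the second is unchanged. A slight increase of $\xi$ then raises both above $\RCF$.

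One might hope that the formula of Theorem~\ref{thm:gauss} holds without any hypothesis, at least for the symmetric channel, where decode-forward gains nothing. It does not.

\begin{theorem}\label{thm:fail}
If $s\ge t$, then $C(R_0)\ge\frac12\log(1+t)+R_0-K''R_0^2$ for a constant $K''$ depending only on $t$. In particular $C(R_0)>\RCF$ for all sufficiently small $R_0>0$.
\end{theorem}
\begin{proof}
The relay can add noise to its observation, so assume $s=t$. Repeat the proof of Theorem~\ref{thm:ach} with $\Delta=0$ and $P^*=\mathcal N(0,1)$. The only change is that the limiting Gaussian pair has correlation $t/(2+2t)$. It is still nondegenerate, so $P(E)$ is still bounded below. The last claim holds because $\RCF$ has slope $s/S<1$ at $R_0=0$.
\end{proof}

So the factor $3$ in the condition $t\ge3s+5/3$ cannot be lowered to $1$ or below for all $s$ by adjusting the additive constant to $0$: equal links already violate the formula.

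At low signal-to-noise ratios, (b) covers every $R_0$ when $s\log(e/s)$ is below a constant multiple of $t^2$. This is sharp up to the logarithm. Regard $\RCF$ as a function of the input power and of $R_0$. At unit power and $R_0=0$, its Hessian determinant is $\mu(1-\mu)[t^2-\mu(1-\mu)]/(1+t)^2$ with $\mu=s/S$. So time sharing beats $\RCF$ for small $R_0>0$ whenever $s(1+t)/S^2>t^2$.

\section{Concluding Remarks}
For every Gaussian primitive relay channel with independent noises, knowing the codebook is of no use to the relay once the link rate is large enough. When the relay is sufficiently weak, it is of no use at any link rate. When the links are equally good and $R_0$ is small, it raises the slope of the capacity to one.

Three questions remain open. We do not know the Gaussian capacity in the intermediate range of $R_0$ when the links are comparable, and we have not optimized the constants in (b). For discrete channels we have the order of the gap but not its constant, and only for a degraded relay. We also do not know whether compress-forward is exactly optimal for discrete channels just below Cover's critical rate.

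\appendices
\section{Proof for Lemma~\ref{lem:disc}}
Delete outputs that never occur. Let $W'=WT$ and $Q'=QT$, and put
\[
M=\max_{x,y}\frac{W(y|x)}{Q(y)},\qquad\epsilon=\sum_y\min_xW(y|x),\qquad\lambda=\min_{\|p\|_1=1}\|pW\|_1 .
\]
Here $M$ is finite because $D(W(\cdot|x)\|Q)\le C_{XY}$, and $\epsilon,\lambda>0$ by regularity. We have $W'(\cdot|x)\le MQ'$, and $\|(p-p')W'\|_1\le(1-\epsilon)\|p-p'\|_1$ for distributions $p,p'$.

Define $\delta$ by $1/(1-\delta)=(1+\theta)M^\theta$, so that $\delta\le\theta(1+\log M)$. Let $\tilde Z^n$ be $Z^n$ with independent erasures of probability $\delta$. Let $Z'^n$ be generated from $Y^n$ through $T$.

Write $\cD(A|B)=\E\,D(P_{A|B}\|Q_A)$. Here $Q_A$ is the product of the laws that the letters of $A$ have under input $P^*$. Conditioning increases $\cD$. Erasing a letter independently with probability $\delta$ multiplies its $\cD$ by $1-\delta$. The chain rule gives
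\begin{equation}\label{hybrid}
\cD(A^n|V)-\cD(B^n|V)=\sum_i\big[\cD(A_i|V,A^{i-1},B_{i+1}^n)-\cD(B_i|V,A^{i-1},B_{i+1}^n)\big].
\end{equation}
Since $Z'^n$ is degraded from $Y^n$ and has the law of $Z^n$,
\begin{equation}\label{start}
nb\le I(V;Z^n)-I(V;Z'^n)=\cD(Z^n|V)-\cD(Z'^n|V).
\end{equation}

\subsection{A single-letter inequality}
For distributions $\alpha$ and $\beta\le MQ'$, the variational formula for relative entropy gives
\begin{align}
D(\alpha\|Q')&\le(1+1/\theta)D(\alpha\|\beta)+\frac1\theta\log\sum_z\frac{\beta(z)^{1+\theta}}{Q'(z)^\theta}\label{dv1}\\
&\le(1+1/\theta)D(\alpha\|\beta)+(1+\theta)M^\theta D(\beta\|Q').\label{dv2}
\end{align}
The second step uses $\log u\le u-1$, and the fact that on $(0,M]$ the second derivative of $u^{1+\theta}$ is at most $\theta(1+\theta)M^\theta$ times that of $u\log u$.

Below we condition on the value of a variable $V_i$. We let $r$ and $\alpha$ be the conditional laws of $X_i$ and $Z_i$, and put $\beta=rW'$. By convexity of relative entropy, $\E\,D(\alpha\|\beta)\le I(V_i;Z_i|X_i)$.

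\subsection{From $Z'$ to $\tilde Z$}
Take $V_i=(V,\tilde Z^{i-1},Z'^{\,n}_{i+1})$. Then $\beta$ is the conditional law of $Z'_i$. By \eqref{dv2},
\[
(1-\delta)D(\alpha\|Q')-D(\beta\|Q')\le D(\alpha\|\beta)/\theta .
\]
Memorylessness gives $I(V_i;Z_i|X_i)\le I(V;Z_i|X^n,Z^{i-1})$, and these terms sum to $na$. So \eqref{hybrid} yields
\begin{equation}\label{leg1}
\cD(\tilde Z^n|V)-\cD(Z'^n|V)\le na/\theta .
\end{equation}

\subsection{From $\tilde Z$ to $Z$}
Now take $V_i=(V,Z^{i-1},\tilde Z_{i+1}^n)$ and $a_i=I(V_i;Z_i|X_i)$. By \eqref{hybrid}, and by the same expansion conditioned on $X^n$,
\begin{equation}\label{leg2}
\cD(Z^n|V)-\cD(\tilde Z^n|V)=\delta\sum_i\cD(Z_i|V_i),\qquad\delta\sum_ia_i\le I(V;Z^n|X^n)-I(V;\tilde Z^n|X^n)\le na .
\end{equation}
Let $Z_{\setminus i}$ be $Z^n$ without its $i$th letter. Let $P_i$ be the conditional law of $X_i$ given $Z_{\setminus i}$, and put $j_i=\cD(Y_i|Z_{\setminus i})$. Pinsker's inequality gives $\E\|P_i-P^*\|_1^2\le2j_i/\lambda^2$.

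The posteriors obtained from the priors $P_i$ and $P^*$ after observing $Z_i$ differ by at most $2M\|P_i-P^*\|_1$ in $\ell_1$. The variable $V_i$ is a randomized function of $Z^n$, so $r$ is the average, given $V_i$, of the first of these posteriors. With $e=\E[\|P_i-P^*\|_1\mid V_i]$, it follows that
\[
\|r-P^*\|_1\le2Me+\|\alpha-Q'\|_1\le2Me+\|\alpha-\beta\|_1+(1-\epsilon)\|r-P^*\|_1 .
\]
Thus $\|r-P^*\|_1\le(2Me+\|\alpha-\beta\|_1)/\epsilon$. Taking the exponent in \eqref{dv1} equal to $1$ gives
\[
D(\alpha\|Q')\le2D(\alpha\|\beta)+\chi^2(\beta\|Q')\le2D(\alpha\|\beta)+M\|r-P^*\|_1^2 .
\]
Averaging and using Pinsker's inequality again, we obtain
\begin{equation}\label{extr}
\cD(Z_i|V_i)\le\Big(2+\frac{4M}{\epsilon^2}\Big)a_i+\frac{16M^3}{\epsilon^2\lambda^2}\,j_i .
\end{equation}

It remains to bound $\sum_ij_i$. By convexity, $j_i\le C_{XY}$. Let $\tilde Y^n$ be $Y^n$ with independent erasures of probability $\Delta$. The hypothesis on $T$ says that $Z$ is statistically degraded from $\tilde Y$. So \eqref{hybrid} gives
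\[
nd\ge\cD(Y^n)-\cD(\tilde Y^n)=\Delta\sum_i\cD(Y_i|Y^{i-1},\tilde Y_{i+1}^n)\ge\Delta\sum_ij_i .
\]
Hence $\sum_ij_i\le n\min\{C_{XY},d/\Delta\}$. Combining this with \eqref{start} and \eqref{leg1}--\eqref{extr} proves the lemma.\qed

\section{Proof for Remark~\ref{rem:egn}}
We use the notation of Theorem~\ref{thm:ach}. It suffices to treat small $R_0$ and $\Delta$. Let $X\sim P^*$. Put $h(x,z)=i(x;z)-C$ if $z$ is not erased, and $h=0$ if it is. Let $V=X$ with probability $f(1+\delta h(X,Z))$, and $V=*$ otherwise, where $f\le1/2$ and $\delta$ is small. Then $I(V;Z|X)=O(f\delta^2)$.

Given $V=*$, the input still has law $P^*$, and the relay's channel is multiplied by $1-f\delta h/(1-f)$. A Taylor expansion shows that the first term of \eqref{egn} equals
\[
I(X;Z)+I(X;Y|V)-I(X;Z|V)=C-f\Delta C+(1-\Delta)vf\delta+O(f^2\delta^2).
\]
Take $f=R_0/(2R_0+2\Delta)$ and $\delta=k(R_0+\Delta)$, with $k$ a large constant. Then the first term is at least $C+R_0$, and the second is $C+R_0-O(R_0(R_0+\Delta))$.\qed

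\section{Proof for Lemma~\ref{lem:stage2}}
We work on the stage \eqref{stage2}. Write $\eta=\zeta/(1+s)$ and $\Phi=\Phi(s')$. By \eqref{stage1}, $\eta s=\mu/(1-\theta_1)$.

\subsection{The derivative}
Let $\psi=(1+s)\E[X|Z]-sZ$ and $\bar\psi=\E[\psi|V,J]-\E[\psi|J]$. Since $\sigma=0$, the pair $(V,J)$ is independent of $X$ given $Z$. Hence
\[
(1+s)x=sz+\bar\psi,\qquad\|\bar\psi\|^2\le\Phi(s)\le\Phi .
\]
The function $1/(1-\theta(\cdot))$ is affine, so $1/(1-\theta(\rho))=\eta s+(1-\mu)/(1-\theta)$. Thus \eqref{zmx} becomes
\[
m+\eta\bar\psi=(1-\mu)z/(1-\theta).
\]
As $d\rho=(1-\mu)d\gamma$, we get $(1-\mu)\xi\|z\|^2d\rho=\|m+\eta\bar\psi\|^2d\theta$. Also $\langle m,\bar\psi\rangle=\langle m,\psi\rangle$, because $m$ is a function of $(V,J)$ with $\E[m|J]=0$. So \eqref{master} gives
\begin{equation}\label{deriv}
-2\xi\,d(L-n\ell)\le\big(2\eta\langle m,\psi\rangle+\eta^2\Phi-\delta\big)d\theta .
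\end{equation}

\subsection{The first-order term}
Let $w=s^2/(s'-s)$ and
\[
X'=\frac{sX+\tilde Z_{\gamma+w}-\tilde Z_\gamma}{s+w}.
\]
This is the conditional mean of $Z$ given $X$ and the increment $\tilde Z_{\gamma+w}-\tilde Z_\gamma$. So $X\to X'\to Z$ is a chain with independent Gaussian increments, and $X'$ has signal-to-noise ratio $s(s+w)/w=s'$. Let $\psi'=(1+s')\E[X|X']-s'X'$. Then $\|\psi'\|^2=\Phi$, and $\E[\psi'|Z]=\psi$ by \eqref{psimart}.

Given $Z$, the variable $X'$ is independent of $(V,J)$, because $\rho\le\gamma$. Moreover $\psi'$ is $\cF_{\gamma+w}$-measurable, so $\langle M_{\gamma+w},\psi'\rangle=\langle Z,\psi'\rangle$. Therefore
\[
\langle m,\psi\rangle=\langle m,\psi'\rangle=\big\langle\E[M_\gamma|V,J]-M_{\gamma+w},\,\psi'\big\rangle+\langle Z-\bar Z,\psi\rangle .
\]
The last term is nonpositive. Indeed $Z-\bar Z=(Z-G_\rho)+\kappa(X-\E[X|J])$, and so
\[
\langle Z-\bar Z,\psi\rangle=\langle Z-\bar Z,(1+s)X-sZ\rangle=\kappa\big(A\,\mmse(A-1)-n\big)\le0 .
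\]
With $\omega=\|M_{\gamma+w}-M_\gamma\|^2$, the Cauchy--Schwarz inequality and the martingale property now give $\langle m,\psi\rangle\le\sqrt{\Phi(\delta+\omega)}$. For any weight $g\in(0,1/2]$, \eqref{deriv} therefore implies
\begin{equation}\label{deriv2}
-2\xi\,d(L-n\ell)\le\big(g\omega-\delta/2+(1+1/g)\eta^2\Phi\big)d\theta .
\end{equation}

\subsection{Paying for the movement of the martingale}
Use the variable $u=(1-\theta_1)/(1-\theta)\in[1,\infty)$, which is affine in $\gamma$. Then $d\theta=(1-\theta_1)du/u^2$. The time $\rho$ corresponds to $u-\mu(u-1)$, and the time $\gamma+w$ to $u+\beta$. Put $F(u)=\|M_\gamma\|^2$, a nondecreasing function. By Lemma~\ref{lem:id},
\[
\omega=F(u+\beta)-F(u),\qquad\delta\ge F(u)-F(u-\mu(u-1)).
\]
Choose the nondecreasing weight
\[
g(u)=\min\Big\{\frac12,\ \frac\mu{2(1+\beta)^2}\max\Big\{1,\frac{u-1}\beta\Big\}\Big\}.
\]
We claim that
\begin{equation}\label{window}
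\int_1^\infty g\,\omega\,\frac{du}{u^2}\le\frac12\int_1^\infty\delta\,\frac{du}{u^2}.
\end{equation}
By Fubini's theorem, it suffices to compare the coefficients of $dF(y)$ for each $y>1$. On the left the coefficient is
\[
\int_{\max\{1,y-\beta\}}^yg\,\frac{du}{u^2}\le\min\{\beta,y-1\}\,g(y)\,\frac{(1+\beta)^2}{y^2}\le\frac{\mu(y-1)}{2y^2}.
\]
On the right it is at least
\[
\frac12\int_y^{(y-\mu)/(1-\mu)}\frac{du}{u^2}=\frac{\mu(y-1)}{2y(y-\mu)} .
\]
This proves \eqref{window}. Its right side is finite: $\delta\le\|M_\gamma-G_\gamma\|^2+\|Z\|^2$, and the integral of $\|M_\gamma-G_\gamma\|^2d\theta$ is at most $2\xi H(V)$.

Finally, $\int_1^\infty\min\{1,\beta/(u-1)\}\,du/u^2=\beta\log(1+1/\beta)$, so
\[
\int_1^\infty\Big(1+\frac1g\Big)\frac{du}{u^2}\le3+2(1+\beta)^2\,\frac\beta\mu\log\Big(1+\frac1\beta\Big).
\]
Integrate \eqref{deriv2} over $[\theta_1,1)$. Using \eqref{window}, the limit $L-n\ell\to0$, and $\eta^2(1-\theta_1)/\xi=\mu/(1+s)$, we obtain the lemma.\qed

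\begin{thebibliography}{99}
\bibitem{vdM} E. C. van der Meulen, ``Three-terminal communication channels,'' \emph{Adv. Appl. Probab.}, vol. 3, pp. 120--154, 1971.
\bibitem{CEG} T. M. Cover and A. El Gamal, ``Capacity theorems for the relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 25, pp. 572--584, 1979.
\bibitem{Cover} T. M. Cover, ``The capacity of the relay channel,'' in \emph{Open Problems in Communication and Computation}. Springer, 1987.
\bibitem{Zhang} Z. Zhang, ``Partial converse for a relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 34, pp. 1106--1110, 1988.
\bibitem{Xue} F. Xue, ``An upper bound on relaying over capacity based on channel simulation,'' arXiv:1210.6740.
\bibitem{WOX} X. Wu, A. \"Ozg\"ur and L.-L. Xie, ``Improving on the cut-set bound via geometric analysis of typical sets,'' arXiv:1602.08540.
\bibitem{LO} J. Liu and A. \"Ozg\"ur, ``Capacity upper bounds for the relay channel via reverse hypercontractivity,'' arXiv:1811.11303.
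\bibitem{WBO} X. Wu, L. P. Barnes and A. \"Ozg\"ur, ```The capacity of the relay channel': Solution to Cover's problem in the Gaussian case,'' arXiv:1701.02043.
\bibitem{BWO} Y. Bai, X. Wu and A. \"Ozg\"ur, ``Information constrained optimal transport: From Talagrand, to Marton, to Cover,'' arXiv:2008.10249.
\bibitem{Liu} J. Liu, ``Minoration via mixed volumes and Cover's problem for general channels,'' arXiv:2012.14521.
\bibitem{EGN} A. El Gamal, A. Gohari and C. Nair, ``A strengthened cutset upper bound on the capacity of the relay channel and applications,'' arXiv:2101.11139.
\bibitem{MHU} M. Mondelli, S. H. Hassani and R. Urbanke, ``A new coding paradigm for the primitive relay channel,'' arXiv:1801.03153.
\bibitem{SES} O. Simeone, E. Erkip and S. Shamai, ``Oblivious relaying for primitive interference relay channels,'' in \emph{Proc. Int. Zurich Seminar on Communications}, 2010.
\bibitem{Pon} J. Ponniah, ``The capacity of the relay channel,'' arXiv:2609.15709.
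\bibitem{Shiu} C. H. M. Shiu, ``Counterexample to a proposed capacity characterization of the relay channel,'' arXiv:2609.18727.
\bibitem{GN} A. Gohari and C. Nair, ``Outer bounds for multiuser settings: The auxiliary receiver approach,'' \emph{IEEE Trans. Inf. Theory}, vol. 68, 2022.
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, pp. 1261--1282, 2005.
\bibitem{Courtade} T. A. Courtade, ``Strengthening the entropy power inequality,'' arXiv:1602.03033.
\bibitem{Lehec} J. Lehec, ``Representation formula for the entropy and functional inequalities,'' \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, vol. 49, pp. 885--899, 2013.
\bibitem{Costa} M. H. M. Costa, ``A new entropy power inequality,'' \emph{IEEE Trans. Inf. Theory}, vol. 31, pp. 751--760, 1985.
\bibitem{EK} A. El Gamal and Y.-H. Kim, \emph{Network Information Theory}. Cambridge University Press, 2011.
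\end{thebibliography}
\end{document}
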